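\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\BB}{\mathbb}
\newcommand{\HH}{\mathbf H}
\newcommand{\HR}{\BB H_{\BB R}}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pf}{\noindent {\it Proof. }}
\newcommand{\qed}{\nopagebreak $\qquad$ $\square$ \vskip5pt}

\begin{document}

\title{\bf Separation of the Series and Continuous Spectrum on
Closed Anti-de Sitter 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kassel and Kobayashi asked whether $L^2$ of a compact pseudo-Riemannian locally
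symmetric space is a discrete sum of eigenspaces. We show that this fails for
closed Lorentzian 3-manifolds of constant negative curvature, and for compact
quotients of each group manifold $SO_0(n,1)$, $n \ge 2$. To our knowledge these
are the first counterexamples modeled on an irreducible symmetric space.
We separate the discrete and
continuous series of $SL(2,\BB R)$ by an integral transform, and we show that
the separation descends to compact quotients. On the non-standard Lorentz space
forms of Goldman we determine the negative part of the Laplacian up to unitary
equivalence. It is purely absolutely continuous, so an arbitrarily small
deformation of a standard manifold destroys all negative eigenvalues.
More generally, unless the second holonomy has dense or lattice image,
the spectrum is pure point exactly when the manifold is standard.
\end{abstract}

\section{Introduction}

In 1985 Kulkarni and Raymond \cite{KR} described the closed complete
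Lorentzian 3-manifolds of constant negative curvature, now called anti-de Sitter
manifolds, and Goldman \cite{Go} found that the classical examples have
unexpected deformations. The model space is $G=PSL(2,\BB R)$, with
$G \times G$ acting by left and right multiplication. Let $\HH$ be the
hyperbolic plane, fix $o \in \HH$ and put $\ell(g)=d(o,go)$. Let
$\Gamma \subset G$ be a torsion-free cocompact lattice, so that
$\Sigma=\Gamma\backslash\HH$ is a closed surface, and let $\rho:\Gamma \to G$
be a homomorphism such that
\begin{equation}  \label{dom}
\ell(\rho(\gamma)) \le \theta\,\ell(\gamma)+C, \qquad \gamma\in\Gamma,
\end{equation}
for some constants $\theta<1$ and $C$. The quotient of $G$ by the action
$g \mapsto \gamma g\rho(\gamma)^{-1}$ is a closed anti-de Sitter manifold
$M_\rho$, and up to finite coverings there are no others \cite{KR,Kl,Ka,GK}.
It is called {\em standard} if $\rho(\Gamma)$ is relatively compact.
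In Goldman's examples $\rho$ takes values in a hyperbolic or parabolic
one-parameter subgroup.

The Laplacian $\square$ of $M_\rho$ is a wave operator, and the compactness of
$M_\rho$ says little about its spectrum. We normalize $\square$ as the Casimir
operator whose eigenvalues on the discrete series of $G$ form the set
$$
D=\{k(k-1) ;\: k=1,2,3,\dots\}.
$$
Kassel and Kobayashi \cite{KK1} proved that all large elements of $D$ are
eigenvalues of $\square$ on $M_\rho$. They later asked whether $L^2$ of a compact
quotient of a semisimple symmetric space always decomposes discretely into
eigenspaces of the invariant differential operators (question (3) in the
introduction of \cite{KK2}). Kobayashi also asked how the eigenvalues behave
when the discrete group is deformed (Problem B in \cite{Ko2}).

The known answers to the first question concern standard quotients.
The decomposition is discrete for a large class of them, which contains the
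standard anti-de Sitter manifolds \cite{KK3,MO}. In the other direction,
Mehdi and Olbrich \cite{MO} recently found continuous spectrum on standard
quotients of the reducible space $G\times G$, where it comes from tensor
products of representations of $G$. They expect continuous spectrum for a few
irreducible spaces as well, but leave this open. As far as we know,
no counterexample modeled on an irreducible space has been established, and the
question has not been decided for any non-standard $M_\rho$.
(The resonances studied in \cite{DGM} belong to non-compact anti-de Sitter
manifolds.)

We show that the answer is negative for closed anti-de Sitter 3-manifolds.
First we prove that for every $\rho$ satisfying (\ref{dom})
$$
L^2(M_\rho)={\cal H}_d\oplus{\cal H}_-,
$$
where ${\cal H}_d$ is spanned by eigenfunctions with eigenvalues in $D$ and
${\cal H}_-$ is the spectral subspace of $(-\infty,0)$
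(Theorem \ref{separation}). Now let $M_\rho$ be one of Goldman's manifolds, with
$\rho$ given by a homomorphism $\omega:\Gamma\to\BB R$, $\omega \ne 0$, and let
$\Delta_\xi$ be the Laplacian of $\Sigma$ twisted by the character
$e^{i\xi\omega}$. Our central result is that
\begin{equation}  \label{main-intro}
\square\bigr|_{{\cal H}_-} \simeq \int_{\BB R}^{\oplus}\Delta_\xi\,d\xi
\end{equation}
in the parabolic case, while in the hyperbolic case the right-hand side occurs
twice. This operator is purely absolutely continuous (Theorem \ref{Goldman}).
Thus the infinitely many negative eigenvalues of $\Gamma\backslash G$ all
disappear under Goldman's deformation, however small it is, and only eigenvalues
from $D$ remain. The analogous deformations of $\Gamma\backslash SO_0(n,1)$
also create absolutely continuous spectrum (Theorem \ref{higher}).

Goldman's manifolds carry a Killing field, but the phenomenon does not depend on
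it. Suppose that $\rho(\Gamma)$ is neither dense in $G$ nor a lattice. We prove
that $L^2(M_\rho)$ decomposes discretely if and only if $M_\rho$ is standard, and
that otherwise $\square$ has absolutely continuous spectrum
(Theorem \ref{dichotomy}). This covers all $M_\rho$ whose holonomy is not
Zariski dense in $G\times G$, and many whose holonomy is. We do not know whether
the equivalence holds in the two excluded cases.

The method has a parallel in the work of Frenkel and Libine \cite{FL}. They study
functions on $SL(2,\BB R)$ through solutions of the ultrahyperbolic equation on
the split quaternions $\HR$, and separate the series by an integral operator
which annihilates the discrete series and weights the continuous series by the
inverse of the Plancherel density. We need an operator that can be
summed over $\Gamma$, and where they use a Poisson integral we use integration
over closed timelike geodesics. This too produces solutions of the
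ultrahyperbolic equation on a domain in $\HR$ (Remark \ref{split}) and
annihilates the discrete series. Its transpose $R$ turns two functions on $\HH$
into a function on $G$, whose spectral density is the product of their spectral
densities divided by the Plancherel density (Proposition \ref{product}).
The group $\Gamma$ acts on the first function directly and on the second through
$\rho$. For a suitable second function, the action of $\rho$ appears only through
a unitary representation $\sigma$ of $\Gamma$ that does not depend on the
spectral parameter. The spectrum of the elliptic Laplacian of $\Sigma$ twisted by
$\sigma$ is then transferred to $M_\rho$.

Section 2 contains the separation of the series and the transfer formula.
In Section 3 we treat $\rho$ with values in the affine group and prove
(\ref{main-intro}). In Section 4 we treat $\rho$ with discrete image and deduce
the criterion for discrete decomposability. The Appendix supplies an auxiliary
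fact about the operators $\Delta_\xi$.

\section{Separation of the Series on $M_\rho$}

\subsection{The Hyperbolic Plane and Twisted Laplacians}  \label{prelim}

We realize $\HH$ as the upper half-plane $\{z=x+iy\}$ with $o=i$,
$\ell(z)=d(o,z)$ and $\Delta=y^2(\partial_x^2+\partial_y^2)$. We denote by $K$
the stabilizer of $o$, by $A$ the group of dilations, by $N$ the group of
translations, and put $B=AN$. The group $G$ acts on functions by
$(gf)(z)=f(g^{-1}z)$, and its Haar measure is normalized to project to the area
measure $dz$. Inner products are linear in the first argument.

Write $\Delta=-(\Lambda^2+\frac14)$ with $\Lambda\ge0$. Let $\phi_\nu(r)$ be the
spherical function with eigenvalue $-(\nu^2+\frac14)$. The operator of averaging
over circles of radius $r$ is $\phi_\Lambda(r)$. For rapidly decreasing $f,f'$
and bounded $h$, the Plancherel formula \cite{He} reads
\begin{equation}  \label{Planch}
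\la h(\Lambda)f,f'\ra=\int_0^\infty h(\nu)\,[f,f'](\nu)\Pl(\nu)\,d\nu,
\qquad \Pl(\nu)=\frac{\nu\tanh\pi\nu}{2\pi},
\end{equation}
where
$$
[f,f'](\nu)=\iint f(z)\overline{f'(z')}\,\phi_\nu(d(z,z'))\,dz\,dz'.
$$

Let ${\cal S}$ be the Fr\'echet space of smooth $f$ on $\HH$ with
$e^{b\ell}\Delta^nf\in L^2(\HH)$ for all $b,n\ge0$. By elliptic regularity, it
consists of the functions all of whose derivatives along Killing fields are
$O(e^{-b\ell})$ for every $b$. Let ${\cal M}$ be the space of even entire
functions with Gaussian decay in each horizontal strip. For $m\in{\cal M}$ we have
\begin{equation}  \label{wave}
m(\Lambda)=\int_{\BB R}\hat m(t)\cos(t\Lambda)\,dt,
\qquad \hat m(t)=O(e^{-b|t|}) \text{ for every $b$}.
\end{equation}
By finite propagation speed, the norm of $e^{b\ell}\cos(t\Lambda)e^{-b\ell}$ on
$L^2(\HH)$ grows at most exponentially in $t$. Hence $m(\Lambda)$ preserves
${\cal S}$. The same formula shows that, for $f\in{\cal S}$, the map
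$\tau\mapsto e^{\tau\Delta}f$ is holomorphic from $\{\re\tau>0\}$ to ${\cal S}$
and tends to $f$ as $\tau\to0^+$.

Let $\sigma$ be a unitary representation of $\Gamma$ in a Hilbert space $V$. We
denote by $L^2(\Sigma,\sigma)$ the space of functions $u:\HH\to V$ with
$u(\gamma z)=\sigma(\gamma)u(z)$ that are square integrable over $\Sigma$. The
Dirichlet form defines a self-adjoint Laplacian
$\Delta_\sigma=-(\Lambda_\sigma^2+\frac14)\le0$ on it. We use only even functions
of $\Lambda_\sigma$, with the variable $\nu$ ranging over
$[0,\infty)\cup i[0,\frac12]$. The Poincar\'e series
$$
P_\sigma(a,\psi)=\sum_{\gamma\in\Gamma}(\gamma a)\cdot\sigma(\gamma)\psi,
\qquad a\in{\cal S},\ \psi\in V,
$$
are smooth and span a dense subspace. Uniqueness for the wave equation gives
$\cos(t\Lambda_\sigma)P_\sigma(a,\psi)=P_\sigma(\cos(t\Lambda)a,\psi)$.
From (\ref{wave}) and unfolding we obtain, for $m \in {\cal M}$,
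\begin{equation}  \label{unfold}
\bigl\la m(\Lambda_\sigma)P_\sigma(a,\psi),P_\sigma(a',\psi')\bigr\ra
=\sum_{\gamma\in\Gamma}\la m(\Lambda)a,\gamma a'\ra\,
\la\psi,\sigma(\gamma)\psi'\ra.
\end{equation}

We also need an identity in the enveloping algebra. Let $X,E,F$ be any basis of
$\mathfrak{sl}(2,\BB C)$ with $[X,E]=-E$, $[X,F]=F$, $[E,F]=2X$. The Casimir
element is $\Omega=X^2+X-EF$. Since $EX=(X+1)E$, induction gives
\begin{equation}  \label{EF}
E^nF^n=\prod_{k=1}^n\bigl((X+k)(X+k-1)-\Omega\bigr).
\end{equation}
One such basis consists of the Killing fields
\begin{equation}  \label{triple}
X=x\partial_x+y\partial_y,\qquad E=\partial_x,\qquad
F=(x^2-y^2)\partial_x+2xy\,\partial_y,
\end{equation}
and it shows that $\Omega$ acts on $\HH$ as $\Delta$. By definition, $\square$ is
the action of $\Omega$ on $G$ and on $M_\rho$. The Laplacian of the Lorentzian
metric of curvature $-1$ is $4\square$.

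\subsection{The Transform $R$ and the Plancherel Density}  \label{transform}

For $a,f\in{\cal S}$ define a function on $G$ by
$$
R(a,f)(g)=\int_{\HH}a(gw)f(w)\,dw=\int_{\HH}a(z)f(g^{-1}z)\,dz.
$$
Directly from the definition, for $m\in{\cal M}$,
$$
R(g_1a,g_2f)(g)=R(a,f)(g_1^{-1}gg_2), \qquad
R(m(\Lambda)a,f)=R(a,m(\Lambda)f),
$$
$$
\square R(a,f)=R(\Delta a,f)=R(a,\Delta f).
$$

\begin{rem}  \label{split}
The transpose of $R$ sends a function on $G$ to its mean $U(z,w)$ over the closed
timelike geodesic $\{g;\:gw=z\}$. It annihilates the discrete series, which has
no $K$-fixed vectors, and $\Delta_zU=\Delta_wU$. Identify $\HR$ with the real
$2\times2$ matrices, let $I_w$ be the generator of the rotations about $w$ with
$I_w^2=-1$, and put $Z=x+yI_w$ for $z=x+iy$. These are coordinates on the set of
matrices with non-real eigenvalues, and in them
$\square_{2,2}(y^{-1}U)=y^{-3}(\Delta_z-\Delta_w)U$. Thus $y^{-1}U$ is harmonic
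in the sense of \cite{FL}. The Euclidean prototype is John's equation for line
integrals \cite{J}.
\end{rem}

\begin{prop}  \label{product}
For $a,a',f,f'\in{\cal S}$ we have
$$
\bigl\la R(a,f),R(a',f')\bigr\ra_{L^2(G)}
=\int_0^\infty[a,a'](\nu)\,[f,f'](\nu)\Pl(\nu)\,d\nu.
$$
\end{prop}

\pf
Let $r=d(z,z')$. Since $G$ is transitive on the pairs of points at distance $r$,
$$
\int_Gf(g^{-1}z)\overline{f'(g^{-1}z')}\,dg=\la\phi_\Lambda(r)f,f'\ra
=\int_0^\infty\phi_\nu(r)\,[f,f'](\nu)\Pl(\nu)\,d\nu.
$$
Multiply by $a(z)\overline{a'(z')}$ and integrate. Fubini's theorem applies
because $|\phi_\nu|\le1$.
\qed

For a function $u$ on $G$ put $(Pu)(g)=\sum_\gamma u(\gamma^{-1}g\rho(\gamma))$,
and define
$$
T(a,f)=PR(a,f)=\sum_{\gamma\in\Gamma}R(\gamma a,\rho(\gamma)f).
$$

\begin{lem}  \label{convergence}
The map $T:{\cal S}\times{\cal S}\to{\cal C}^\infty(M_\rho)$ is well defined and
continuous. There are constants $b_0,C$ such that
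$$
\|T(a,f)\|_{L^\infty}\le C\|e^{b_0\ell}a\|_{L^\infty}\|e^{b_0\ell}f\|_{L^\infty},
\qquad \|T(a,f)\|_{L^1}\le\|a\|_{L^1}\|f\|_{L^1}.
$$
\end{lem}

\pf
Since $\ell(g)\le\ell(gw)+\ell(w)$ and $e^{-2\ell}$ is integrable on $\HH$,
$$
|R(a,f)(g)|\le Ce^{-b\ell(g)}\|e^{b\ell}a\|_{L^\infty}
\|e^{(b+2)\ell}f\|_{L^\infty}.
$$
By (\ref{dom}),
$\ell(\gamma^{-1}g\rho(\gamma))\ge(1-\theta)\ell(\gamma)-\ell(g)-C$. Hence the
series converges locally uniformly once $b(1-\theta)>1$. A derivative in $g$
replaces $f$ by its derivatives along Killing fields, with coefficients at most
exponential in $\ell(\gamma)$, and these are absorbed by increasing $b$.
The $L^1$ bound follows by unfolding.
\qed

\subsection{The Discrete and Continuous Series Components}

Let ${\cal H}_c\subset L^2(M_\rho)$ be the closed span of the functions $T(a,f)$.

\begin{lem}  \label{ladder}
Let $u\in{\cal C}_c^\infty(G)$ transform by a character under left translations
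by $K$. Then $p(\square)Pu\in{\cal H}_c$ for some real polynomial $p \ne 0$
with all its roots in $D$.
\end{lem}

\pf
Let $\mathfrak{sl}(2,\BB C)$ act by left translations, and choose the basis
$X,E,F$ with $iX$ in the Lie algebra of $K$. Replacing it by $-X,F,E$ if
necessary, we have $Xu=-nu$ with an integer $n\ge0$. Then $F^nu$ is left
$K$-invariant, so $(F^nu)(g)=f(g^{-1}o)$ with $f\in{\cal C}_c^\infty(\HH)$.
As $a$ runs through an approximate identity at $o$, the functions
$R(E^na,f)=E^nR(a,f)$ converge in ${\cal C}_c^\infty(G)$ to $E^nF^nu$.
By (\ref{EF}), $E^nF^nu=\prod_{k=1}^n(k(k-1)-\square)u$.
\qed

Eigenfunctions in $L^2$ are understood in the sense of distributions. To identify
them with eigenvectors of a self-adjoint operator we need the first assertion of
the next theorem.

\begin{thm}  \label{separation}
The closure of $\square$ on ${\cal C}^\infty(M_\rho)$ is self-adjoint, and its
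spectrum lies in $(-\infty,0]\cup D$. Thus
$L^2(M_\rho)={\cal H}_d\oplus{\cal H}_-$, where ${\cal H}_d$ and ${\cal H}_-$ are
the spectral subspaces of $D$ and $(-\infty,0)$. Moreover,
${\cal H}_-\subset{\cal H}_c$, and
\begin{equation}  \label{evolution}
e^{it\square}T(e^{\tau\Delta}a,f)=T(e^{(\tau+it)\Delta}a,f),
\qquad \re\tau>0,\ t\in\BB R.
\end{equation}
\end{thm}

\pf
The function $v(\tau)=T(e^{\tau\Delta}a,f)$ is holomorphic with values in
${\cal C}^\infty(M_\rho)$, satisfies $v'=\square v$, and tends to $T(a,f)$ as
$\tau\to0^+$. Since $\square$ is symmetric, $\|v(1+it)\|$ is constant.

Suppose that $h\in L^2(M_\rho)$ and $\square h=\lambda h$ with
$\lambda\notin\BB R$. Then $\la v(\tau),h\ra=ce^{\bar\lambda\tau}$ is bounded on
$1+i\BB R$, so $c=0$. Hence $h\perp{\cal H}_c$, and Lemma \ref{ladder} gives
$p(\bar\lambda)\la Pu,h\ra=0$. The functions $Pu$ from that lemma span a dense
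subspace, so $h=0$. This proves the self-adjointness. Formula (\ref{evolution})
follows, and it shows that ${\cal H}_c$ reduces $\square$.

For real $\tau\ge1$, the product $\la v(\tau+s),v(\tau-s)\ra$ does not depend on
$s \in (-\tau,\tau)$. The heat semigroup contracts $L^1(\HH)$, so by
Lemma \ref{convergence}
$$
\|v(\tau)\|^2=\la v(2\tau-1),v(1)\ra\le\|a\|_{L^1}\|f\|_{L^1}\|v(1)\|_{L^\infty}.
$$
If $\Pi$ is the spectral projection of a compact interval in $(0,\infty)$, then
$\Pi v(\tau)=e^{\tau\square}\Pi T(a,f)$. This stays bounded only if
$\Pi T(a,f)=0$. Hence $\square\le0$ on ${\cal H}_c$.

Finally, let $h\perp{\cal H}_c$ have compact spectral support disjoint from $D$.
For $u$ and $p$ as in Lemma \ref{ladder}, write $h=p(\square)h'$ with
$h'\perp{\cal H}_c$. Then $\la Pu,h\ra=\la p(\square)Pu,h'\ra=0$, so $h=0$.
Therefore ${\cal H}_c^\perp\subset{\cal H}_d$, and the remaining assertions follow.
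\qed

\subsection{The Transfer Formula}

\begin{prop}  \label{transfer}
Let $\sigma$ be a unitary representation of $\Gamma$ with vectors $\psi,\psi'$,
let $m\in{\cal M}$, and let $f_l,f_l'\in{\cal S}$ be finitely many functions
such that
$$
\sum_l[f_l,\rho(\gamma)f_l'](\nu)=m(\nu)\,\la\psi,\sigma(\gamma)\psi'\ra,
\qquad \gamma\in\Gamma,\ \nu>0.
$$
Then, for all $a,a'\in{\cal S}$,
$$
\sum_l\bigl\la T(a,f_l),T(a',f_l')\bigr\ra_{L^2(M_\rho)}
=\bigl\la m(\Lambda_\sigma)P_\sigma(a,\psi),P_\sigma(a',\psi')\bigr\ra.
$$
\end{prop}

\pf
Unfolding, which is justified by the estimates of Lemma \ref{convergence},
turns the left-hand side into
$\sum_\gamma\sum_l\la R(a,f_l),R(\gamma a',\rho(\gamma)f_l')\ra$. By
Proposition \ref{product} and (\ref{Planch}), the sum over $l$ equals
$\la m(\Lambda)a,\gamma a'\ra\la\psi,\sigma(\gamma)\psi'\ra$.
Now apply (\ref{unfold}).
\qed

\section{Holonomy in the Affine Group}

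\subsection{An Isometric Embedding}

In this section $\rho$ is non-trivial and takes values in $B$. An element
$g:z\mapsto\alpha z+\beta$ of $B$ acts unitarily on $L^2(\BB R)$ by
$$
(\varpi(g)\psi)(k)=\alpha^{1/2}e^{-ik\beta}\psi(\alpha k).
$$
We put $\sigma=\varpi\circ\rho$. No $g\ne1$ fixes a non-zero vector, so
$\Delta_\sigma$ has no kernel.

\begin{prop}  \label{embedding}
There is an isometry $J:L^2(\Sigma,\sigma)\to{\cal H}_-$ such that
$Je^{it\Delta_\sigma}=e^{it\square}J$ for all $t\in\BB R$.
\end{prop}

\pf
The formula
$$
f_{\psi,w}(x+iy)=\frac1{\sqrt{2\pi}}\int_{\BB R}
e^{ikx}\psi(k)\,|k|^{-1/2}w(|k|y)\,dk
$$
defines a unitary map from $L^2(\BB R)\otimes L^2(\BB R_+,r^{-2}dr)$ onto
$L^2(\HH)$. The group $B$ acts on the first factor by $\varpi$, and $\Delta$ acts
on the second by $r^2(\partial_r^2-1)$. The latter operator is diagonalized by
the Kontorovich--Lebedev transform \cite{Le}
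$$
\tilde w(\nu)=\int_0^\infty w(r)K_{i\nu}(r)\,r^{-3/2}dr,
$$
whose Plancherel measure is $2\pi^{-2}\nu\sinh(\pi\nu)\,d\nu$ on $\nu>0$.

From now on $\psi\in{\cal C}_c^\infty(\BB R\setminus\{0\})$, and
$w\in{\cal C}_c^\infty(\BB R_+)$ is real. Then $f_{\psi,w}$ is a Schwartz
function of $x$ with compact support in $y$, so it lies in ${\cal S}$.
Dividing by $\Pl(\nu)$ we obtain
$$
[f_{\psi,w},gf_{\psi',w'}](\nu)=c_w(\nu)c_{w'}(\nu)\,\la\psi,\varpi(g)\psi'\ra,
\qquad c_w(\nu)=\Bigl(\frac4\pi\cosh\pi\nu\Bigr)^{1/2}\tilde w(\nu).
$$
The function $\tilde w$ is even, entire and bounded in horizontal strips, since
$|K_{i\nu}(r)|\le K_{|\im\nu|}(r)$. Hence
$c_wc_{w'}e^{-\tau(\nu^2+1/4)}\in{\cal M}$ for $\re\tau>0$. Also, $c_w$ is real
on $[0,\infty)\cup i[0,\frac12]$. Proposition \ref{transfer} now says that
\begin{equation}  \label{J}
J:\quad c_w(\Lambda_\sigma)e^{\tau\Delta_\sigma}P_\sigma(a,\psi)
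\quad\mapsto\quad T(a,e^{\tau\Delta}f_{\psi,w})=T(e^{\tau\Delta}a,f_{\psi,w})
\end{equation}
preserves the inner products of all these vectors, $\re \tau>0$.

A vector orthogonal to all left-hand sides of (\ref{J}) has its spectral measure
supported on the common zeros of the $c_w$. The only common zero in the range of
$\nu$ is $i/2$, which corresponds to $\ker\Delta_\sigma=0$. Thus $J$ extends to
an isometry on all of $L^2(\Sigma,\sigma)$. It intertwines the two groups by
(\ref{evolution}), and so its image lies in ${\cal H}_-$.
\qed

\subsection{The Spectrum of Goldman's Manifolds}

Let $\omega:\Gamma\to\BB R$ be a non-zero homomorphism, and let $\rho(\gamma)$ be
either $z\mapsto z+\omega(\gamma)$ (the parabolic case) or
$z\mapsto e^{\omega(\gamma)}z$ (the hyperbolic case). We assume (\ref{dom}),
which holds whenever $\omega$ is small. Recall that $\Delta_\xi$ is the Laplacian
of $\Sigma$ twisted by $e^{i\xi\omega}$.

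\begin{thm}  \label{Goldman}
The restriction of $\square$ to ${\cal H}_-$ is unitarily equivalent to
$\int_{\BB R}^\oplus\Delta_\xi\,d\xi$ in the parabolic case, and to the sum of
two copies of this operator in the hyperbolic case. It is purely absolutely
continuous. In particular, all eigenvalues of $\square$ lie in $D$, and
the eigenfunctions do not span $L^2(M_\rho)$.
\end{thm}

\pf
We first show that $J$ is onto ${\cal H}_-$. Let $L$ be the group $N$ or $A$ that
contains $\rho(\Gamma)$. Right translations by $L$ descend to isometries of
$M_\rho$, and they send $T(a,f)$ to $T(a,gf)$, $g \in L$. Hence they preserve
${\cal H}_c$, ${\cal H}_-$ and the orthogonal complement ${\cal W}$ of the image
of $J$ in ${\cal H}_-$.

Let $u\in{\cal W}$ and $a\in{\cal S}$. Letting $\tau\to0^+$ in (\ref{J}), we get
$\la T(a,f_{\psi,w}),u\ra=0$. For $f\in{\cal C}_c^\infty(\HH)$ put
$$
f_s(z)=f(z-s),\qquad h(s)=\la T(a,f_s),u\ra,\qquad s\in\BB R.
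$$
By Lemma \ref{convergence}, $h(s)=O((1+|s|)^{2b_0})$. Let $\eta$ be a function
with Fourier transform in ${\cal C}_c^\infty(\BB R\setminus\{0\})$. The Fourier
transform in $x$ of $\int\eta(s)f_s\,ds$ is smooth and has compact support in
$\{k\ne0,\ y>0\}$. Approximating it by sums of products in the variables $k$ and
$|k|y$, we see that $\int\eta(s)f_s\,ds$ is a limit in ${\cal S}$ of sums of
functions $f_{\psi,w}$. Therefore $\int\eta h\,ds=0$. So the Fourier transform of
$h$ is supported at $0$, and $h$ is a polynomial of degree at most $2b_0$.

In the parabolic case $h$ is a matrix coefficient of the unitary action of $N$.
It is bounded, hence constant. Thus the difference between $u$ and any of its
$N$-translates is orthogonal to ${\cal H}_c$. It also lies in ${\cal H}_c$, so it
vanishes. Then $u$ is a measurable $N$-invariant function on
$\Gamma\backslash G$, which is constant by ergodicity of the horocycle flow.
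Since constants lie in ${\cal H}_d$, we get $u=0$.

In the hyperbolic case take $n>2b_0$ and the basis (\ref{triple}). Since
$h^{(n)}(0)=0$ for every $f$, we have $\la T(a,E^nF^nf),u\ra=0$.
Let ${\cal X}$ be the skew-adjoint generator of the action of $A$, so that
${\cal X}T(a,f)=T(a,Xf)$. The operators ${\cal X}$ and $\square$ commute strongly
and are reduced by ${\cal W}$. We may therefore assume that $u$ has compact joint
spectral support in $i\BB R\times(-\infty,0)$. By (\ref{EF}), the vector
$p({\cal X},\square)^*u\in{\cal H}_c$ is orthogonal to ${\cal H}_c$, where
$$
p(i\xi,\lambda)=\prod_{k=1}^n\bigl((i\xi+k)(i\xi+k-1)-\lambda\bigr).
$$
The $k$-th factor has imaginary part $(2k-1)\xi$, and it is positive when $\xi=0$
and $\lambda<0$. So $p$ has no zeros on the spectral support of $u$, and $u=0$.

Thus $\square|_{{\cal H}_-}\simeq\Delta_\sigma$. In the parabolic case $\sigma$
is the direct integral of the characters $e^{i\xi\omega}$ with respect to $d\xi$.
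In the hyperbolic case the Mellin transform on $k>0$ and on $k<0$ gives two
copies of this integral.

Choose a real closed 1-form on $\Sigma$ with periods $\omega$ and denote it also
by $\omega$. Then $\Delta_\xi$ is equivalent to $-(d+i\xi\omega)^*(d+i\xi\omega)$
on $L^2(\Sigma)$, a polynomial family of elliptic operators with fixed principal
part. It has an orthonormal eigenbasis and eigenvalues $\lambda_n(\xi)$ that are
real-analytic on $\BB R$ (\cite{Kat}, Theorem VII.3.9). If some $\lambda_n$ were
a constant $\lambda$, the analytic Fredholm theorem would make $\lambda$ an
eigenvalue for all complex $\xi$. Proposition \ref{no-flat} in the Appendix
excludes this. Multiplication by a non-constant real-analytic function is purely
absolutely continuous, and the theorem follows.
\qed

Note that (\ref{main-intro}) is unchanged when $\omega$ is replaced by
$\epsilon\omega$, $\epsilon\ne0$. So the negative part of $\square$ is the same
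operator along the whole deformation, except at $\epsilon=0$, where it is pure
point.

\begin{rem}
The absence of negative eigenvalues can be stable. Let
$\Gamma_1=\la a,b \mid [a,b]^2\ra \subset G$ be the group of a hyperbolic torus
with one cone point, and let $\rho:\Gamma_1\to A$ be small and non-trivial.
Torsion elements lie in $\ker\rho$, so $\Gamma_1$ acts freely on $G$.
Every nearby $\rho$ still kills $[a,b]$, hence is conjugate into $A$. Applying
Theorem \ref{Goldman} to a finite cover, we see that no small deformation of
$\Gamma_1$ in $G\times G$ has a negative eigenvalue.
\end{rem}

\subsection{Non-Abelian Affine Holonomy}

\begin{prop}  \label{affine}
For every non-trivial $\rho:\Gamma\to B$ satisfying (\ref{dom}), the operator
$\square$ has a non-zero absolutely continuous part.
\end{prop}

\pf
Let $e^{\omega(\gamma)}$ be the dilation factor of $\rho(\gamma)$. By
Theorem \ref{Goldman} we may assume $\omega\ne0$, and by
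Proposition \ref{embedding} it is enough to consider $\Delta_\sigma$.
We use Cook's method \cite{RS}.

Restrict $\varpi$ to $k>0$ and substitute $k=e^r$. Then $z\mapsto\alpha z+\beta$
acts on $L^2(\BB R,dr)$ by $\psi(r)\mapsto e^{-i\beta e^r}\psi(r+\log\alpha)$.
Since $B$ is contractible, there is a smooth map $s:\HH\to B$ with
$s(\gamma z)=\rho(\gamma)s(z)$. Let $\alpha(z)$, $\beta(z)$ be its coefficients.
The forms $d\log\alpha$ and $\eta=\alpha^{-1}d\beta$ descend to $\Sigma$. The
first has periods $\omega$, and we denote it by $\omega$. Writing sections as
$\varpi(s(z))v(z)$, we identify this part of $\Delta_\sigma$ with
$$
-\nabla^*\nabla \quad\text{on } L^2(\Sigma\times\BB R), \qquad
\nabla=d_\Sigma+\omega\,\partial_r-ie^r\eta.
$$
Let $\Delta'$ be the same operator with $\eta=0$. The Fourier transform in $r$
decomposes $\Delta'$ into the operators $\Delta_\xi$. Near $\xi=0$ the top
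eigenvalue $\lambda(\xi)$ is simple, with analytic unit eigenfunction $e_\xi$. It
vanishes at $0$ and is negative for small $\xi\ne0$. Choose a non-zero
$c\in{\cal C}_c^\infty(\BB R)$ supported near $0$ in a set where
$\lambda'\ge2\epsilon>0$, and put
$$
v_t(z,r)=\int e^{i\xi r+it\lambda(\xi)}c(\xi)e_\xi(z)\,d\xi=e^{it\Delta'}v_0.
$$
The spectral measure of $v_0$ is absolutely continuous. The $H^1$ norm of $v_t$
is constant, and integration by parts shows that $v_t$ and its derivatives are
$O((t+|r|)^{-n})$ for every $n$ in the region $t\ge1$, $r\ge-\epsilon t$.

Let $\chi(r)$ be smooth, equal to $1$ for $r\le-1$ and to $0$ for $r\ge0$. Then
$\chi v_t$ is a smooth section, so it lies in the domain of $\Delta_\sigma$. The
operator $\Delta_\sigma\chi-\chi\Delta'$ has order one and coefficients
$O(e^{-|r|})$. Hence $\|(\Delta_\sigma\chi-\chi\Delta')v_t\|$ is integrable over
$t\ge1$, and $v=\lim_{t\to+\infty}e^{-it\Delta_\sigma}\chi v_t$ exists. Since
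$\|(1-\chi)v_t\|\to0$,
$$
\la e^{it'\Delta_\sigma}v,v\ra=\lim_{t\to+\infty}\la\chi v_{t+t'},\chi v_t\ra
=\la e^{it'\Delta'}v_0,v_0\ra.
$$
So $v$ has the same spectral measure as $v_0$.
\qed

\subsection{The Group Manifolds $SO_0(n,1)$}

In this subsection only, $\Gamma$ is a torsion-free cocompact lattice in
$SO_0(n,1)$ with a non-zero homomorphism $\omega:\Gamma\to\BB R$. Such lattices
exist for all $n\ge2$ \cite{Mi}. Let $\rho(\gamma)$ be the dilation of the upper
half-space by $e^{\omega(\gamma)}$. For small $\omega$, condition (\ref{dom})
holds and the quotient $M_\rho$ of $SO_0(n,1)$ is a closed manifold
\cite{Gh,Ko1}.

\begin{thm}  \label{higher}
There is a non-zero closed subspace of $L^2(M_\rho)$ that is orthogonal to all
$L^2$ eigenfunctions of the Laplacian and lies in the absolutely continuous
subspace of each of its self-adjoint extensions.
\end{thm}

\pf
Put $\delta=(n-1)/2$. Formulas (\ref{Planch})--(\ref{unfold}),
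Propositions \ref{product} and \ref{transfer} and Lemma \ref{convergence} use only
two-point homogeneity, finite propagation speed and exponential volume growth.
They remain valid with $\frac14$ replaced by $\delta^2$ and with $\Pl(\nu)$
proportional to
$\nu\sinh(\pi\nu)\,\mathbf\Gamma(\delta+i\nu)\mathbf\Gamma(\delta-i\nu)$, where
$\mathbf\Gamma$ is Euler's function. Define $f_{\psi,w}$ with $k\in\BB R^{n-1}$
and the factor $|k|^{-\delta}$, and define $\tilde w$ with the factor
$r^{-\delta-1}$. Then $c_w$ becomes a positive multiple of
$\bigl(\mathbf\Gamma(\delta+i\nu)\mathbf\Gamma(\delta-i\nu)\bigr)^{-1/2}
\tilde w(\nu)$. The products $c_wc_{w'}$ are entire and grow at most
exponentially in horizontal strips. On $[0,\infty)\cup i[0,\delta]$ the $c_w$ are
real, and their only common zero is $i\delta$. Hence (\ref{J}) again defines an
isometry $J:L^2(\Sigma,\sigma)\to L^2(M_\rho)$.

The right-hand side $v(\tau)$ of (\ref{J}) is smooth and satisfies $v'=\square v$.
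Therefore $J$ intertwines $\Delta_\sigma$ with every self-adjoint extension of
$\square$. If $u\in L^2$ and $\square u=\lambda u$, then
$\la v(\tau+it),u\ra=e^{it\bar\lambda}\la v(\tau),u\ra$, so $J^*u$ is zero or an
eigenvector of $\Delta_\sigma$. Thus the image under $J$ of the absolutely
continuous subspace of $\Delta_\sigma$ has the required properties. It is not
zero, because $\Delta_\sigma$ is a multiple of $\int^\oplus\Delta_\xi\,d\xi$ and
the top eigenvalue of $\Delta_\xi$ is analytic and non-constant near $\xi=0$.
\qed

\section{Discrete Holonomy and Discrete Decomposability}

\subsection{Superpositions of Horocyclic Waves}

We return to $G=PSL(2,\BB R)$ and suppose that $Q=\rho(\Gamma)$ is infinite,
discrete and not a lattice. Being finitely generated, $Q$ is virtually free and
its limit set is not the whole circle. So there is a bounded open interval
$I\subset\BB R$ with $qI\cap I=\varnothing$ for all $q\in Q\setminus\{1\}$. We
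construct a wave on $\HH$ that is orthogonal in energy, at all times, to its
translates by $Q$. The construction is modeled on the translation representation
of Lax and Phillips \cite{LP}.

Fix a non-zero $\psi\in{\cal C}_c^\infty(I)$, and let
${\cal P}(z,s)=y/((x-s)^2+y^2)$ be the Poisson kernel.

\begin{lem}  \label{decay}
Let $h$ be an entire function with Gaussian decay in horizontal strips that
vanishes on $i\BB Z$. Then
$$
f_h(z)=\frac1{2\pi}\int_{\BB R}\int_{\BB R}{\cal P}(z,s)^{\frac12+i\nu}
h(\nu)\psi(s)\,ds\,d\nu
$$
belongs to ${\cal S}$.
\end{lem}

\pf
Since $\Delta f_h$ has the same form, it is enough to show that
$f_h=O(e^{-b\ell})$ for all $b$. Put
$\Psi(r)=\frac1{2\pi}\int r^{-1/2-i\nu}h(\nu)\,d\nu$ for $r>0$. Shifting the
contour, we see that $\Psi$ and its derivatives vanish to infinite order at $0$
and $\infty$. By Mellin inversion,
\begin{equation}  \label{moments}
\int_0^\infty\Psi(r)\,r^{n-1/2}dr=h(-in)=0,\qquad n\in\BB Z.
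\end{equation}
We have $f_h(z)=\int\Psi(1/{\cal P}(z,s))\psi(s)\,ds$. When $x^2+y^2$ is large,
$1/{\cal P}\ge ce^{\ell(z)}$ for $s \in I$, and the estimate follows.
When $x^2+y^2$ is bounded, $e^{\ell(z)}\le C/y$. In this region put
$\epsilon=\sqrt y$ and $s=x+\epsilon t$, so that
$$
f_h(z)=\epsilon\int_{\BB R}\Psi(t^2+\epsilon^2)\,\psi(x+\epsilon t)\,dt.
$$
This is a smooth function of $(x,\epsilon)\in\BB R^2$. Its Taylor coefficients at
$\epsilon=0$ are combinations of the products
$\psi^{(l)}(x)\int\Psi^{(k)}(t^2)t^l\,dt$. The integrals vanish for odd $l$ by
parity. For even $l$ they vanish by (\ref{moments}), after substituting $r=t^2$
and integrating by parts. So $f_h=O(y^n)$ for every $n$.
\qed

Let $f_0$ and $f_1$ be the functions $f_h$ for $h=\nu\sinh(\pi\nu)e^{-\nu^2}$ and
$h=\nu^2\sinh(\pi\nu)e^{-\nu^2}$ respectively.

\begin{lem}  \label{wandering}
There is a constant $C>0$ such that, for $q\in Q$,
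$$
[\Lambda^2f_0,qf_0](\nu)+[f_1,qf_1](\nu)=\delta_{q,1}\,m(\nu),\qquad
m(\nu)=C\nu^2\cosh^2(\pi\nu)e^{-2\nu^2}.
$$
\end{lem}

\pf
By Helgason's Plancherel theorem \cite{He}, each of the two maps
$$
{\cal F}^\pm:\quad u\mapsto\int_0^\infty\int_{\BB R}
{\cal P}(z,s)^{\frac12\pm i\nu}u(\nu,s)\,ds\,\Pl(\nu)\,d\nu
$$
is a constant multiple of a unitary map from
$L^2(\BB R_+\times\BB R,\Pl(\nu)\,d\nu\,ds)$ onto $L^2(\HH)$, and carries
multiplication by $\nu$ to $\Lambda$. Put
$f^\pm={\cal F}^\pm(\cosh(\pi\nu)e^{-\nu^2}\psi)$. Then $f_0=f^++f^-$ and
$f_1=\Lambda(f^+-f^-)$. For a bounded function $\chi$ the mixed terms cancel in
the sum
$$
\la\chi(\Lambda)\Lambda^2f_0,qf_0\ra+\la\chi(\Lambda)f_1,qf_1\ra
=2\sum_\pm\la\chi(\Lambda)\Lambda^2f^\pm,qf^\pm\ra.
$$
Since ${\cal P}(q^{-1}z,s)={\cal P}(z,qs)q'(s)$, the function $qf^\pm$ is the
image under ${\cal F}^\pm$ of a function supported in $\BB R_+\times qI$. Hence
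the right-hand side vanishes for $q\ne1$. For $q=1$ it equals
$\int_0^\infty\chi m\Pl\,d\nu$. Now compare with (\ref{Planch}).
\qed

\subsection{Coverings with More than One End}

Let $Y=\ker\rho\backslash\HH$. This is a covering of $\Sigma$ with deck group $Q$.

\begin{prop}  \label{ends}
The Laplacian $\Delta_Y$ has a non-zero absolutely continuous part.
\end{prop}

The proof rests on a known lemma, for which see Carey and Pincus \cite{CP} and
Voiculescu \cite{Vo}. We include the short argument.

\begin{lem}  \label{trace}
Let $S$ be a bounded self-adjoint operator with purely singular spectrum on a
separable Hilbert space. If $W$ is bounded and $[S,W]$ is of trace class, then
$\tr[S,W]=0$.
\end{lem}

\pf
Suppose first that $S$ is multiplication by $x$ on $L^2(\mu)$, with $\mu$ finite
and singular. Choose finitely many disjoint intervals of total length less than
$\epsilon$ that carry all but $\epsilon$ of the mass. The projection $\Pi$ onto
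the span of their indicator functions has $\|[S,\Pi]\|_1\le2\epsilon$ in the
trace norm, and $\Pi\to1$ strongly as $\epsilon\to0$. In general, do this with
$\epsilon=n^{-2}$ in the first $n$ cyclic summands. We obtain finite rank
projections $\Pi_n\to1$ with $\|[S,\Pi_n]\|_1\to0$, and
$\tr[S,W]=\lim\tr(\Pi_n[S,W])=\lim\tr([\Pi_n,S]W)=0$.
\qed

\noindent{\it Proof of Proposition \ref{ends}. }
Let $Q_0\subset Q$ be a free subgroup of finite index and $q$ one of its free
generators. There is a continuous $Q_0$-equivariant map from $Y$ to the Cayley
tree of $Q_0$. It is proper because $Q_0\backslash Y$ is compact, and onto because
its image is connected and invariant. Remove the midpoint of the edge $[1,q]$,
and let $Y_+$ be the preimage of the half-tree containing $q$. Then
$\partial Y_+$ is compact, $qY_+\subset Y_+$, and $Y_+\setminus qY_+$ has
positive measure. Let $\chi$ be the indicator function of $Y_+$, and put
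$(Uu)(z)=u(q^{-1}z)$.

Let $k_t$ be the heat kernel of $Y$ and $S=e^{\Delta_Y/2}$. For fixed $t$ the
kernel is positive and $O(e^{-b\,d(z,z')})$ for every $b$. Fix $z_0\in Y$ and put
$w(z)=e^{-d(z,z_0)}$. Then $w\in L^2(Y)$, so $Sw$ and $wS$ are Hilbert--Schmidt.
The kernel of $[S,\chi]$ vanishes unless $z$ and $z'$ are separated by
$\partial Y_+$, and in that case $d(z,z')\ge d(z,z_0)+d(z',z_0)-C$. Hence
$w^{-1}[S,\chi]$ and $[S,\chi]w^{-1}$ are Hilbert--Schmidt too. Since $U$
commutes with $S$, the operator
$$
[S^2,\chi U]=(Sw)\bigl(w^{-1}[S,\chi]U\bigr)+\bigl([S,\chi]w^{-1}\bigr)(wSU)
$$
is of trace class. Computing the traces of the two products from their kernels,
we find
$$
\tr[S^2,\chi U]=\int_Yk_1(z,qz)\bigl(\chi(qz)-\chi(z)\bigr)\,dz>0.
$$
By Lemma \ref{trace}, the spectrum of $S^2=e^{\Delta_Y}$ is not purely singular.
\qed

\begin{prop}  \label{discrete}
If $\rho(\Gamma)$ is infinite, discrete and not a lattice, then $\square$ has a
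non-zero absolutely continuous part.
\end{prop}

\pf
Let $\sigma$ be the regular representation of $Q$ composed with $\rho$, and let
$\delta_1$ be the basis vector at $1\in Q$. Then $L^2(\Sigma,\sigma)=L^2(Y)$, and
$P_\sigma(a,\delta_1)$ becomes $a_Y=\sum_{\gamma\in\ker\rho}\gamma a$. These
functions are dense in $L^2(Y)$. By Lemma \ref{wandering},
Proposition \ref{transfer} and (\ref{evolution}),
\begin{multline*}
\bigl\la e^{it\square}T(e^\Delta a,\Lambda^2f_0),T(a',f_0)\bigr\ra
+\bigl\la e^{it\square}T(e^\Delta a,f_1),T(a',f_1)\bigr\ra  \\
=\bigl\la e^{it\Delta_Y}m(\Lambda_Y)e^{\Delta_Y}a_Y,a'_Y\bigr\ra.
\end{multline*}
If $\square$ were purely singular, both sides would be Fourier transforms of
singular measures for all $a,a'$. Then $m(\Lambda_Y)e^{\Delta_Y}$ would vanish on
the absolutely continuous subspace of $\Delta_Y$. Since $m$ has only countably
many zeros, this contradicts Proposition \ref{ends}.
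\qed

\subsection{A Spectral Characterization of Standard Manifolds}

\begin{thm}  \label{dichotomy}
Let $\rho$ satisfy (\ref{dom}), and suppose that $\rho(\Gamma)$ is neither dense
in $G$ nor a lattice. Then the following are equivalent:
\begin{enumerate}
\item $M_\rho$ is standard;
\item $L^2(M_\rho)$ is the Hilbert sum of the eigenspaces of $\square$;
\item $\square$ has no absolutely continuous spectrum.
\end{enumerate}
\end{thm}

\pf
The implication from 1 to 2 is known \cite{KK3,MO}. Indeed, if
$\rho(\Gamma)\subset K$, then $K$ acts on $M_\rho$ on the right, and on each
$K$-type $\square$ agrees with an elliptic operator. By Theorem \ref{separation},
2 implies 3.

Suppose that $M_\rho$ is not standard, so that the closure $L$ of $\rho(\Gamma)$
is a non-compact proper subgroup. If $L$ is discrete, Proposition \ref{discrete}
applies. Otherwise the identity component of $L$ is conjugate to $A$, $N$ or $B$,
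and we may assume that $L$ lies in $B$ or in the normalizer of $A$. In the first
case Proposition \ref{affine} applies. In the second, $M_\rho$ has a covering of
degree at most two which is one of Goldman's manifolds, so $\square$ is
absolutely continuous on ${\cal H}_-$ by Theorem \ref{Goldman}. This subspace is
not zero, because the principal symbol of $\square$ takes both signs.
\qed

Every non-Fuchsian representation of a closed surface group in $G$ satisfies
(\ref{dom}) for a suitable hyperbolic structure on the surface \cite{GKW,DT}.
In particular, $\rho$ may be any surjection onto a non-abelian Schottky group.
Then $\{(\gamma,\rho(\gamma))\}$ is Zariski dense in $G\times G$, so $M_\rho$ has
no Killing fields, and $\square$ has absolutely continuous spectrum.

\section{Appendix: Dependence of the Eigenvalues on the Character}

Here we prove the fact used at the end of the proof of Theorem \ref{Goldman}.
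Passing to non-unitary characters is the method of Thomas \cite{Th}. The use of a
holomorphic phase with critical points is due to Bukhgeim \cite{Bu} and, on
Riemann surfaces, to Guillarmou and Tzou \cite{GT}.

\begin{prop}  \label{no-flat}
Let $\omega:\Gamma\to\BB R$ be a non-zero homomorphism and $\lambda\in\BB R$.
There is a $\zeta\in\BB C$ such that $\Delta u=\lambda u$ has no non-zero solution
on $\HH$ with $u(\gamma z)=e^{\zeta\omega(\gamma)}u(z)$.
\end{prop}

\subsection{Choice of the Characters}

Let $\Phi$ be a holomorphic function on $\HH$ with
$\Phi(\gamma z)=\Phi(z)+\omega(\gamma)+i\omega^*(\gamma)$, where $\omega^*$ is
real. Let $z_l\in\HH$ represent the zeros of the form $\alpha=d\Phi$ on $\Sigma$.
Near $z_l$ choose a coordinate $t$ with $\Phi=\Phi(z_l)+t^{d_l}$, $d_l\ge2$.

For a unitary character $\chi$ of $\Gamma$, let ${\cal O}(\chi)$ be the space of
holomorphic 1-forms on $\HH$ with multiplier $\chi$. Expand
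$\beta\in{\cal O}(\chi)$ near $z_l$ as $\sum_k\beta_{l,k}t^kdt$. We call the
coefficients with $0\le k\le d_l-2$ the {\em jet} of $\beta$, and give
$\beta_{l,k}$ the weight $s_{l,k}=(k+1)/d_l\in(0,1)$. If $\chi\ne1$, a form with
zero jet vanishes, by the maximum principle for $\beta/\alpha$. Let
${\cal O}^s(\chi)$ be the subspace where the jet coefficients of weight less than
$s$ vanish. For $\tau>0$ put
$$
j_\tau\beta=(\tau^{-s_{l,k}}\beta_{l,k})_{l,k},\qquad |\beta|_\tau=|j_\tau\beta|.
$$

For $\kappa=\xi+i\tau \in \BB C$ let $\chi_\kappa=e^{i(\xi\omega+\tau\omega^*)}$.
Division by $e^{i\re(\bar\kappa\Phi)}$ identifies ${\cal O}^s(\chi_\kappa)$ with
the kernel of $\bar\partial+\frac i2\kappa\bar\alpha$ on a fixed holomorphic line
bundle over $\Sigma$. This is a holomorphic family of Fredholm operators, so the
dimension of the kernel is minimal outside a discrete subset of $\BB C$. Fix a
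real $\xi$ outside these finitely many subsets, with $\chi_\xi\ne1$. By
recurrence on a torus, there is a sequence $\tau\to\infty$ along which
$$
\chi^\pm=\chi_{\xi\pm i\tau}\to\chi_\xi \qquad\text{and}\qquad
e^{i\tau\im\Phi(z_l)}\to1 \text{ for all $l$}.
$$
All limits below are taken along this sequence, and all estimates are uniform in
the forms involved.

\begin{lem}  \label{matching}
For each $\beta\in{\cal O}(\chi^-)$ there is a $\beta'\in{\cal O}(\chi^+)$ with
$j_\tau\beta'=j_\tau\beta+o(|\beta|_\tau)$.
\end{lem}

\pf
By upper semicontinuity and the choice of $\xi$, the spaces ${\cal O}^s(\chi^\pm)$
eventually have the same dimension as ${\cal O}^s(\chi_\xi)$, and therefore
converge to it. Take a basis $\beta_i$ of ${\cal O}(\chi_\xi)$ adapted to the
filtration by the ${\cal O}^s$. Let $s_i$ be the largest $s$ with
$\beta_i\in{\cal O}^s$, and choose $\beta_i^\pm\in{\cal O}^{s_i}(\chi^\pm)$
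converging to $\beta_i$. Both vectors $\tau^{s_i}j_\tau\beta_i^\pm$ tend to the
part of weight $s_i$ of the jet of $\beta_i$, and these limits are linearly
independent. So the linear map $\beta_i^-\mapsto\beta_i^+$ has the required
property.
\qed

\subsection{Oscillatory Integrals}

Put $\Theta=e^{\tau(\bar\Phi-\Phi)}$, a function of modulus one. We write
$\|\cdot\|_{(s)}$ for the $H^s$ norm of a function or form with a unitary
multiplier, regarded as a section of a flat bundle over $\Sigma$.

\begin{lem}  \label{oscillatory}
Multiplication by $\Theta$ has norm $o(1)$ from $H^1$ to $H^{-1}$. For
$\beta\in{\cal O}(\chi^-)$ and $\beta'\in{\cal O}(\chi^+)$ we have
\begin{equation}  \label{small}
\|\Theta\bar\beta\|_{(-1)}=o(|\beta|_\tau),\qquad
\|\Theta\beta'\|_{(-1)}=o(|\beta'|_\tau),
\end{equation}
\begin{equation}  \label{positive}
\frac i2\int_\Sigma\Theta\,\beta'\wedge\bar\beta
=\sum_{l,k}c_{l,k}\,(j_\tau\beta')_{l,k}\overline{(j_\tau\beta)_{l,k}}
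+o(|\beta|_\tau|\beta'|_\tau),
\end{equation}
with constants $c_{l,k}>0$.
\end{lem}

\pf
On a fundamental polygon, the products of two functions from the unit ball of
$H^1$ form a relatively compact subset of $L^1$, and $\Theta\to0$ in the weak-$*$
topology of $L^\infty$. This gives the first assertion.

Let $\varrho$ be a smooth cutoff in the coordinate disc at $z_l$, put $d=d_l$ and
$\delta=\tau^{-1/d}$, and let $0\le k\le d-2$. We claim that
\begin{equation}  \label{local}
\|\Theta\varrho\,t^k\|_{(-1)}+\|\Theta\varrho\,\bar t^k\|_{(-1)}
=O(\delta^{k+3/2})=o(\tau^{-s_{l,k}}).
\end{equation}
Pair with $h$ such that $\|h\|_{(1)}=1$, so that $\|h\|_{L^4}\le C$, and split the
integral smoothly at $|t|\sim\delta$. The inner part is $O(\delta^{k+3/2})$ by
H\"older's inequality. In the outer part use
$\Theta=-(\tau d\,t^{d-1})^{-1}\partial_t\Theta$ and integrate by parts. The result
is at most
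$$
C\delta^d\int_{|t|\ge\delta}\bigl(|t|^{k-d}|h|+|t|^{k-d+1}|\nabla h|\bigr)
=O(\delta^{k+3/2}),
$$
again by H\"older's inequality. This proves (\ref{local}).

Choose radial cutoffs $\varrho_l$ with disjoint supports, equal to $1$ near $z_l$,
and write
$$
\beta=\beta_0+\eta\alpha,\qquad
\beta_0=\sum_l\sum_{k\le d_l-2}\beta_{l,k}\varrho_lt^kdt,
$$
and likewise $\beta'=\beta_0'+\eta'\alpha$. Since $\chi^\pm\to\chi_\xi\ne1$, the
jet controls every ${\cal C}^n$ norm of the form uniformly. All weights are less
than $1$, so $\eta$ is smooth with $\|\eta\|_{{\cal C}^2}=o(\tau|\beta|_\tau)$,
and similarly for $\eta'$. Now (\ref{small}) follows from (\ref{local}) and the
identities $\Theta\alpha=-\tau^{-1}\partial\Theta$,
$\Theta\bar\alpha=\tau^{-1}\bar\partial\Theta$. The same identities give
$$
\int\Theta\eta'\alpha\wedge\bar\beta
=\pm\frac1\tau\int\Theta\,\partial\eta'\wedge\bar\beta,\qquad
\int\Theta\beta_0'\wedge\bar\eta\bar\alpha
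=\pm\frac1\tau\int\Theta\,\bar\partial(\bar\eta\beta_0').
$$
These are $o(|\beta|_\tau|\beta'|_\tau)$, by (\ref{small}) and by (\ref{local})
with a slightly larger cutoff.

It remains to compute $\int\Theta\beta_0'\wedge\bar\beta_0$. We have
$\Theta(z_l)\to1$. The area integral of
$e^{-2i\tau\im t^d}\varrho_l^2t^k\bar t^{k'}$ vanishes for $k\ne k'$, by rotation
through $2\pi/d$. For $k=k'$, the substitution $w=t^d$ turns it into $1/d$ times
the Fourier transform of $\varrho_l^2|w|^{2s-2}$, $s=s_{l,k}$, at a frequency of
length $2\tau$. For $0<s<1$, the Fourier transform of $|w|^{2s-2}$ on the plane is
a positive multiple of $|\cdot|^{-2s}$. So the integral is
$(c_{l,k}+o(1))\tau^{-2s}$ with $c_{l,k}>0$, which proves (\ref{positive}).
\qed

\subsection{Proof of Proposition \ref{no-flat}}

\pf
Take $\zeta=\tau-i\xi$, let $u$ be a solution, and put $p=e^{-\tau\Phi}u$,
$q=e^{-\tau\bar\Phi}\bar\partial u$. Their multipliers are $\overline{\chi^+}$ and
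$\overline{\chi^-}$, and
$$
\bar\partial p=\Theta q,\qquad \partial q=\bar\Theta pV,
$$
where $V$ is a fixed multiple of the area form. By the Hodge decomposition,
$q=\bar\beta+r$ with $\beta\in{\cal O}(\chi^-)$ and $r$ in the image of
$\bar\partial$. Since $\chi^\pm\to\chi_\xi\ne1$, the scalar Laplacians twisted by
$\overline{\chi^\pm}$ have uniformly bounded inverses $L^2\to H^2$. Consequently
$$
\|r\|_{(1)}\le C\|\partial q\|_{(0)}\le C'\|p\|_{(0)},\qquad
\|p\|_{(0)}\le C\|\bar\partial p\|_{(-1)}.
$$
By Lemma \ref{oscillatory},
$\|\bar\partial p\|_{(-1)}\le o(|\beta|_\tau)+o(\|r\|_{(1)})$. Hence
\begin{equation}  \label{remainder}
\|p\|_{(0)}+\|r\|_{(1)}=o(|\beta|_\tau).
\end{equation}
Let $\beta'$ be given by Lemma \ref{matching}. The form $p\beta'$ descends to
$\Sigma$, and Stokes' theorem gives
$$
0=\int_\Sigma\beta'\wedge\bar\partial p
=\int_\Sigma\Theta\,\beta'\wedge\bar\beta+\int_\Sigma\Theta\,\beta'\wedge r.
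$$
By (\ref{positive}), the first integral on the right has modulus at least
$c|\beta|_\tau^2$, with $c>0$ fixed. By (\ref{small}) and (\ref{remainder}), the
second is $o(|\beta|_\tau^2)$. So $\beta=0$ for large $\tau$, and then
$p=0$ by (\ref{remainder}).
\qed

\begin{thebibliography}{GKW}

\bibitem[Bu]{Bu} A.~L.~Bukhgeim, {\em Recovering a potential from Cauchy data in
the two-dimensional case}, J. Inverse Ill-Posed Probl. {\bf 16} (2008).

\bibitem[CP]{CP} R.~W.~Carey, J.~D.~Pincus, {\em Unitary equivalence modulo the
trace class for self-adjoint operators}, Amer. J. Math. {\bf 98} (1976).

\bibitem[DGM]{DGM} B.~Delarue, C.~Guillarmou, D.~Monclair, {\em Spectra of
Lorentzian quasi-Fuchsian manifolds}, arXiv:2504.21762.

\bibitem[DT]{DT} B.~Deroin, N.~Tholozan, {\em Dominating surface group
representations by Fuchsian ones}, Int. Math. Res. Not. (2016).

\bibitem[FL]{FL} I.~Frenkel, M.~Libine, {\em Split quaternionic analysis and
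separation of the series for $SL(2,\BB R)$ and $SL(2,\BB C)/SL(2,\BB R)$},
Adv. Math. {\bf 228} (2011).

\bibitem[Gh]{Gh} \'E.~Ghys, {\em D\'eformations des structures complexes sur les
espaces homog\`enes de $SL(2,\BB C)$}, J. Reine Angew. Math. {\bf 468} (1995).

\bibitem[Go]{Go} W.~M.~Goldman, {\em Nonstandard Lorentz space forms},
J. Differential Geom. {\bf 21} (1985).

\bibitem[GK]{GK} F.~Gu\'eritaud, F.~Kassel, {\em Maximally stretched laminations
on geometrically finite hyperbolic manifolds}, Geom. Topol. {\bf 21} (2017).

\bibitem[GKW]{GKW} F.~Gu\'eritaud, F.~Kassel, M.~Wolff, {\em Compact anti-de
Sitter 3-manifolds and folded hyperbolic structures on surfaces},
Pacific J. Math. {\bf 275} (2015).

\bibitem[GT]{GT} C.~Guillarmou, L.~Tzou, {\em Calder\'on inverse problem with
partial data on Riemann surfaces}, Duke Math. J. {\bf 158} (2011).

\bibitem[He]{He} S.~Helgason, {\em Groups and Geometric Analysis},
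Academic Press, 1984.

\bibitem[J]{J} F.~John, {\em The ultrahyperbolic differential equation with four
independent variables}, Duke Math. J. {\bf 4} (1938).

\bibitem[Ka]{Ka} F.~Kassel, {\em Quotients compacts d'espaces homog\`enes r\'eels
ou $p$-adiques}, thesis, Universit\'e Paris-Sud, 2009.

\bibitem[KK1]{KK1} F.~Kassel, T.~Kobayashi, {\em Poincar\'e series for
non-Riemannian locally symmetric spaces}, Adv. Math. {\bf 287} (2016).

\bibitem[KK2]{KK2} F.~Kassel, T.~Kobayashi, {\em Spectral analysis on
pseudo-Riemannian locally symmetric spaces}, Proc. Japan Acad. Ser. A
{\bf 96} (2020), 69--74.

\bibitem[KK3]{KK3} F.~Kassel, T.~Kobayashi, {\em Spectral analysis on standard
locally homogeneous spaces}, arXiv:1912.12601.

\bibitem[Kat]{Kat} T.~Kato, {\em Perturbation Theory for Linear Operators},
2nd ed., Springer, 1976.

\bibitem[Kl]{Kl} B.~Klingler, {\em Compl\'etude des vari\'et\'es lorentziennes
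\`a courbure constante}, Math. Ann. {\bf 306} (1996).

\bibitem[Ko1]{Ko1} T.~Kobayashi, {\em Deformation of compact Clifford--Klein
forms of indefinite-Riemannian homogeneous manifolds}, Math. Ann. {\bf 310} (1998).

\bibitem[Ko2]{Ko2} T.~Kobayashi, {\em Intrinsic sound of anti-de Sitter
manifolds}, arXiv:1609.05986.

\bibitem[KR]{KR} R.~S.~Kulkarni, F.~Raymond, {\em 3-dimensional Lorentz
space-forms and Seifert fiber spaces}, J. Differential Geom. {\bf 21} (1985).

\bibitem[LP]{LP} P.~D.~Lax, R.~S.~Phillips, {\em Translation representations for
the solution of the non-Euclidean wave equation}, Comm. Pure Appl. Math.
{\bf 32} (1979).

\bibitem[Le]{Le} N.~N.~Lebedev, {\em Special Functions and Their Applications},
Prentice-Hall, 1965.

\bibitem[MO]{MO} S.~Mehdi, M.~Olbrich, {\em Harmonic analysis on compact standard
quotients of non-Riemannian semisimple symmetric spaces}, arXiv:2607.25528.

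\bibitem[Mi]{Mi} J.~J.~Millson, {\em On the first Betti number of a constant
negatively curved manifold}, Ann. of Math. {\bf 104} (1976).

\bibitem[RS]{RS} M.~Reed, B.~Simon, {\em Methods of Modern Mathematical Physics
III: Scattering Theory}, Academic Press, 1979.

\bibitem[Th]{Th} L.~E.~Thomas, {\em Time dependent approach to scattering from
impurities in a crystal}, Comm. Math. Phys. {\bf 33} (1973).

\bibitem[Vo]{Vo} D.~Voiculescu, {\em Some results on norm-ideal perturbations of
Hilbert space operators}, J. Operator Theory {\bf 2} (1979).

\end{thebibliography}

\end{document}
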